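\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumerate,fullpage,hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\smallmat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\kron}[2]{\left(\frac{#1}{#2}\right)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
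\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{$\F_q$-points on modular curves beyond the Weil bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the genus $g$ of a modular curve $X_H$ can be, as a power of $q$, before its number of $\F_q$-points may fail to have the expected size. The Weil bound gives an asymptotic formula for $g\le q^{1/2-\delta}$, and Petrow went slightly further for the classical families. We prove an asymptotic formula with a power saving for $g\le q^{3/4-\delta}$, uniformly over all open subgroups $H\le\GL_2(\Zhat)$ with surjective determinant, and we show that the exponent $3/4$ is optimal.

It follows that the largest prime not dividing the level at which a modular curve of genus at most $g$ can fail to have local points is $g^{4/3+o(1)}$. For $X_0(N)$ we obtain the asymptotic formula for $N\le q^{1-\delta}$, the range that Petrow predicted from square-root cancellation. The main new ingredient is a sharp bound for exponential sums over cosets of arbitrary subgroups of $\SL_2(\Z/m\Z)$.
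\end{abstract}

\maketitle

\section{Introduction}

An open subgroup $H\le\GL_2(\Zhat)$ of level $N$ with $\det(H)=\Zhat^\times$ determines a modular curve $X_H$, which is smooth and proper over $\Z[1/N]$ with geometrically connected fibers. If $g$ is its genus and $q$ is a power of a prime $p\nmid N$, then the Weil bound reads
\[
\bigl|\#X_H(\F_q)-q-1\bigr|\le 2g\sqrt q .
\]
This gives $\#X_H(\F_q)\sim q$ when $q/g^2\to\infty$, and it produces a point when $q\ge 4g^2$. For smaller $q$ one needs cancellation among the $2g$ eigenvalues of Frobenius. We are concerned with the following question.
\begin{center}
\begin{minipage}{14cm}
What is the least exponent $\theta$ such that, for every $H$, the curve $X_H$ has an $\F_q$-point, and indeed the expected number of them, once $q\gg_\eps g^{\theta+\eps}$?
\end{minipage}
\end{center}
\smallskip

Since $\#X_H(\F_q)$ measures how often the Frobenius of an elliptic curve over $\F_q$ lies in a conjugate of $H$, this is a question about equidistribution with growing level. That subject has a substantial literature: for results in the range of the Weil bound see \cite{Lenstra,Howe,CH,KP}, for product formulas counting an isogeny class see \cite{Gekeler,Katz,AG}, and for the trace of Frobenius in progressions of modulus up to $p^{1/2-\eps}$ see \cite{DKS}. The closest earlier work is that of Petrow \cite[Corollaries 1.3 and 1.5]{Petrow}, who used the Petersson formula to lower the exponent $2$ for the classical families; see Table~\ref{table:ranges}. For general $H$ we know of no earlier improvement on the exponent $2$.

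\subsection{Main Theorem}

We show that the answer is $\theta=4/3$. Throughout the paper $H$ is an open subgroup of $\GL_2(\Zhat)$ of level $N$ and index $i$ with $\det(H)=\Zhat^\times$, and $q$ is a power of a prime $p\nmid N$. We assume $-I\in H$, as adjoining $-I$ does not change $X_H$.

\begin{definition}
The \defi{supersingular term} $s_H(q)$ is $(p-1)i/12$ if $q$ is a square and the scalar $\sqrt q$ lies in the image of $H$ in $\GL_2(\Z/N\Z)$, and is $0$ otherwise.
\end{definition}

\begin{theorem}\label{T:main}
Let $0<\delta<3/4$. If $X_H$ has genus $g\le q^{3/4-\delta}$, then
\[
\#X_H(\F_q)=q+s_H(q)+O\bigl(q^{1-\delta^2/13}\bigr),
\]
where the implied constant depends only on $\delta$.
\end{theorem}

The exponent $3/4$ cannot be increased, even if one asks only for a single point.

\begin{proposition}\label{P:sharp}
Let $N=3^r$, and let $H$ be the inverse image of the subgroup of $\GL_2(\Z/N\Z)$ generated by the scalars and $\smallmat{1}{0}{0}{-1}$. Then $X_H$ has genus $g=1+N^2(N-6)/27$, and for all large $r$ there is a prime $p>g^{4/3}/250$ with $X_H(\F_p)=\emptyset$.
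\end{proposition}

\begin{table}[htp]
\def\arraystretch{1.2}
\begin{tabular}{lccc}
curve & Weil bound & Petrow \cite{Petrow} & this paper\\\toprule
$X_0(N)$ & $2$ & $40/21$ & $1$\\
$X_1(N)$ & $2$ & $41/22$ & $4/3$\\
$X(N)$, with $q\equiv1\bmod N$ & $2$ & $21/11$ & $4/3$\\
arbitrary $X_H$ & $2$ & -- & $4/3$ (optimal)\\\bottomrule
\end{tabular}
\medskip
\caption{Exponents $\theta$ for which the asymptotic formula is proved for all prime powers $q\gg g^{\theta+\eps}$ coprime to the level. When $q=p$ and the count depends only on the trace modulo $N$, as for $X_1(N)$ with $N$ a prime not dividing $p-1$, the exponent $1$ follows from \cite{DKS}.}
\label{table:ranges}
\end{table}

The proof does not use any classification of subgroups. The exponent comes from the following estimate, in which $e(t)=e^{2\pi\sqrt{-1}\,t}$ and $\omega(m)$ is the number of primes dividing $m$.

\begin{theorem}\label{T:exp}
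For every $m\ge1$, every subgroup $G\le\SL_2(\Z/m\Z)$, and every $\gamma\in\GL_2(\Z/m\Z)$,
\[
\Bigl|\sum_{x\in G}e\bigl(\tr(\gamma x)/m\bigr)\Bigr|\le 12^{\omega(m)}m^{3/2}.
\]
\end{theorem}

\begin{remark}
If $m=n^2$, $\gamma=I$, and $G$ is the kernel of reduction modulo $n$, then the sum has absolute value $m^{3/2}$. For the full group and squarefree $m$ the sum reduces to a Kloosterman sum (see \cite[Section 2.2]{BK}, for example), and for prime $m$ the theorem follows quickly from Kondo's evaluation of nonabelian Gauss sums \cite{Kondo}. The work lies in treating prime powers, and subgroups that are not products of their local factors.
\end{remark}

\subsection{Outline of proof}

There are four steps, followed by the examples.
\begin{itemize}\setlength{\itemsep}{2pt}
\item In Section~\ref{S:curves} we write $\#X_H(\F_q)$ as a sum over elliptic curves, using the moduli-theoretic point count of \cite{Zywina,RSZB}. It involves only the coset of elements of $H$ with determinant $q$.
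\item In Section~\ref{S:exp} we prove Theorem~\ref{T:exp}. We view the sum as a value of a bilinear form and split this form according to the characters of an abelian normal subgroup. Some pieces may have large norm, but the characters that occur form a group, and the average over any group is small.
\item In Section~\ref{S:traces} we deduce that the traces in our coset have a density whose sum over any interval equals the length of the interval, with an error of about $i^{2/3}$. The Hasse interval has length $4\sqrt q$, which accounts for the threshold $i\approx q^{3/4}$.
\item In Section~\ref{S:count} we express the contribution of each isogeny class as the product of this density and a quadratic $L$-value, and we average the $L$-values with a large sieve inequality.
\item In Section~\ref{S:local} we prove Proposition~\ref{P:sharp} and treat local obstructions.
\end{itemize}
The results that we quote are collected in Section~\ref{S:prior}.

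\subsection{Applications}

A standard first step in determining $X_H(\Q)$ is to look for a prime $p\nmid N$ with $X_H(\F_p)=\emptyset$, a search that the Weil bound limits to $p<4g^2$; see \cite[Section 5.2]{RSZB}. We can say how far such obstructions really extend.

\begin{corollary}\label{C:local}
For every $\eps>0$ there is an effectively computable $c_\eps$ such that $X_H$ has a non-cuspidal $\F_q$-point whenever $q\ge c_\eps(g+1)^{4/3+\eps}$. Let $P(g)$ be the largest prime $p$ for which some $X_H$ of genus at most $g$ and level prime to $p$ has no $\Q_p$-points. Then for large $g$ we have
\[
g^{4/3}\ll P(g)\ll_\eps g^{4/3+\eps}.
\]
\end{corollary}

Petrow \cite[Section 1.2]{Petrow} observed that square-root cancellation among the zeros of the zeta function of $X_0(N)$ would give the asymptotic formula for $q\gg N^{1+\eps}$. We obtain this range unconditionally, though not the square-root cancellation itself.

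\begin{corollary}\label{C:X0}
Let $0<\delta<1$. If $p\nmid N$ and $N\le q^{1-\delta}$, then
\[
\#X_0(N)(\F_q)=q+\mathbf 1_{q\text{ is a square}}\cdot\frac{p-1}{12}\,N\prod_{\ell\mid N}\Bigl(1+\frac1\ell\Bigr)+O_\delta\bigl(q^{1-\delta^2/13}\bigr).
\]
\end{corollary}

\section{The modular curves $X_H$ over $\F_q$}\label{S:curves}

\subsection{Notation}

The letter $\ell$ always denotes a prime. We abbreviate $\GL_2(\Z/m\Z)$ and $\SL_2(\Z/m\Z)$ to $\GL_2(m)$ and $\SL_2(m)$. We put $\Z_M\coloneqq\prod_{\ell\mid M}\Z_\ell$, and write $m\mid M^\infty$ if every prime factor of the positive integer $m$ divides $M$. Compact groups and their cosets carry their invariant probability measures. We write $\chi_\Delta=\kron{\Delta}{\cdot}$ for the Kronecker symbol. The quantity $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, on $\delta$, and on the integer $k$ of Section~\ref{S:count}, but never on $H$ or $q$.

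\subsection{The coset of determinant $q$}

Let $\Gamma\coloneqq H\cap\SL_2(\Zhat)$. It has index $i$ in $\SL_2(\Zhat)$, and its level $M_0$ divides $N$. Let $M\coloneqq\operatorname{lcm}(M_0,2)$ if $p$ is odd and $M\coloneqq M_0$ if $p=2$. Thus $p\nmid M$ and $pM$ is even. Let $\Gamma_M$ be the image of $\Gamma$ in $\SL_2(\Z_M)$, and put
\[
G_q\coloneqq\{x\in\GL_2(\Z_M):\det x=q\}.
\]
Choose $\gamma\in H$ whose determinant has component $q$ at every $\ell\ne p$, and let $C\coloneqq\gamma\Gamma_M\subseteq G_q$. For $x\in G_q$ define
\[
\Phi(x)\coloneqq\#\{y\in\Gamma_M\backslash\SL_2(\Z_M): yxy^{-1}\in C\}.
\]
This depends only on $x$ modulo $M$. Every coset of $H$ has a representative in $\SL_2(\Zhat)$, so $\Phi(x)$ is the number of fixed points on $H\backslash\GL_2(\Zhat)$ of any matrix in $\GL_2(\Z_{MN})$ of determinant $q$ that lifts $x$. In particular, $\Phi$ is invariant under conjugation by $\GL_2(\Z_M)$. Since $\Phi$ is a sum of the indicator functions of $i$ conjugates of $C$, each of measure $1/i$, every continuous function $f$ on $\Z_M$ satisfies
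\begin{equation}\label{E:push}
\int_{G_q}f(\tr x)\,\Phi(x)\,dx=\int_{\Gamma_M}f\bigl(\tr(\gamma x)\bigr)\,dx .
\end{equation}

\subsection{Points via moduli}

For an elliptic curve $E/\F_q$, let $F_E\in G_q$ be the matrix of Frobenius on $\prod_{\ell\mid M}T_\ell E$, defined up to conjugacy. Let $X_H^\infty$ be the set of cusps and $Y_H$ its complement. By \cite[Section 5.1]{RSZB}, which refines \cite[Section 3]{Zywina}, we have
\begin{equation}\label{E:moduli}
\#Y_H(\F_q)=\sum_{E/\F_q}\frac{\Phi(F_E)}{\#\Aut_{\F_q}(E)},
\end{equation}
where the sum is over $\F_q$-isomorphism classes.

The geometric cusps are the orbits of $U=\{\smallmat1*01\}$ on $H\backslash\GL_2(\Zhat)$, and Frobenius permutes them through $\smallmat q001$; see \cite[VI.5]{DR} or \cite[Section 2.3]{RSZB}. By the orbit-stabilizer theorem, the number of stable orbits is the average number of fixed points of an element of $\smallmat q001U$. Hence
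\begin{equation}\label{E:cusps}
\#X_H^\infty(\F_q)=\int_{\Z_M}\Phi\bigl(\smallmat qu01\bigr)\,du .
\end{equation}

\section{Prior results}\label{S:prior}

We rely on the following published results.

\begin{enumerate}\setlength{\itemsep}{4pt}
\item\label{B:index} A congruence subgroup of $\operatorname{PSL}_2(\Z)$ of genus $g$ has index less than $128(g+1)$, by Zograf \cite{Zograf}. Its level is the width of one of its cusps, and so is at most its index, by Wohlfahrt \cite{Wohlfahrt} and Larcher \cite{Larcher}. Thus $M\le 2i\ll g+1$.

\item\label{B:ord} Let $a^2<4q$ and $p\nmid a$, and let $b\ge1$ be such that $\Delta=(a^2-4q)/b^2$ is an integer congruent to $0$ or $1$ modulo $4$. There are exactly $h(\Delta)$ isomorphism classes of $E/\F_q$ with trace $a$ and endomorphism ring of discriminant $\Delta$, and every ordinary curve arises in this way \cite{Waterhouse}, \cite[Section 4]{Schoof}. By the class number formula, the sum of $1/\#\Aut_{\F_q}(E)$ over these classes is $\sqrt{|\Delta|}\,L(1,\chi_\Delta)/2\pi$. For such $E$ and $p\nmid n$, Frobenius is scalar on $E[n]$ if and only if $n\mid b$ \cite[Theorem 2.1]{DT}.

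\item\label{B:ss} The trace of a supersingular $E/\F_q$ satisfies $a^2\in\{0,q,2q,3q,4q\}$, and $O(\sqrt q\log q)$ isomorphism classes have $a^2\neq4q$ \cite[Theorems 4.2 and 4.6]{Schoof}. If $q$ is a square, then for each sign the curves with $a=\pm2\sqrt q$ have Frobenius $\pm\sqrt q$, and the sum of $1/\#\Aut_{\F_q}(E)$ over them is $(p-1)/24$, by the Eichler--Deuring mass formula.

\item\label{B:kondo} For each irreducible complex representation $\rho$ of $\GL_2(\ell)$ there are a quadratic \'etale $\F_\ell$-algebra $K$ and a character $\vartheta$ of $K^\times$ such that, for all $d\in\F_\ell^\times$,
\[
\sum_{\det x=d}e(\tr x/\ell)\rho(x)=\pm\ell\sum_{z\in K,\ \Nm z=d}\vartheta(z)e(\Tr z/\ell)\cdot\mathrm{Id}.
\]
This is Kondo's theorem \cite{Kondo}, averaged over the twists of $\rho$ by characters of the determinant; it can also be read off from the character table. The sum over $z$ has absolute value at most $2\sqrt\ell$, by Weil \cite{Weil} (for $K$ a field, see \cite{Li}).

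\item\label{B:HB} Heath-Brown's large sieve \cite[Corollary 3]{HB} states that for complex numbers $c_n$,
\[
\sum_{\chi}\Bigl|\sum_{n\le Z}c_n\chi(n)\Bigr|^2\ll(QZ)^\eps\,Z\,(Q+Z)\max_n|c_n|^2,
\]
where $\chi$ runs over the real primitive characters of conductor at most $Q$.

\item\label{B:BT} For $x>n$, a reduced residue class modulo $n$ contains at most $2x/(\varphi(n)\log(x/n))$ primes up to $x$ (the Brun--Titchmarsh inequality \cite{MV}).
\end{enumerate}

\section{Exponential sums over subgroups of $\SL_2(m)$}\label{S:exp}

In this section we prove Theorem~\ref{T:exp}. Here $m\ge 1$ and $\gamma\in\GL_2(m)$ are arbitrary.

\subsection{A bilinear form}

We give the space of complex functions on $\SL_2(m)$ the $L^2$-norm for counting measure, and define
\[
B(u,v)\coloneqq\sum_{x,y\in\SL_2(m)}u(x)v(y)\,e\bigl(\tr(x\gamma y)/m\bigr).
\]
Let $n$ be the largest integer with $n^2\mid m$. The kernel of $\SL_2(m)\to\SL_2(m/n)$ is the abelian group
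\[
A=\{I+(m/n)Z: Z\in M_2(\Z/n\Z),\ \tr Z=0\},
\]
which is killed by $n$. For a character $\xi$ of $A$ let
\[
U_\xi\coloneqq\{u:u(zx)=\xi(z)u(x)\text{ for }z\in A\},\qquad
V_\xi\coloneqq\{v:v(yz)=\xi(z)v(y)\text{ for }z\in A\}.
\]
The substitution $(x,y)\mapsto(zx,yz^{-1})$ preserves $\tr(x\gamma y)$, so $B(U_\xi,V_{\xi'})=0$ unless $\xi=\xi'$. Let $\beta(\xi)$ be the norm of $B$ on $U_\xi\times V_\xi$.

\begin{proposition}\label{P:average}
For every character $\xi$ of $A$, the average of $\beta(\xi^r)$ over $r\in(\Z/n\Z)^\times$ is at most $12^{\omega(m)}m^{3/2}$.
\end{proposition}

\begin{proof}
By the Chinese remainder theorem, $B$, $U_\xi$, and $V_\xi$ are tensor products of the corresponding objects for the prime powers exactly dividing $m$, with $\gamma$ multiplied by a unit in each factor. Norms are multiplicative in tensor products, and the average over $r$ also factors. We may therefore assume $m=\ell^j$.

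Suppose $j=1$, so that $A$ is trivial. Since $\tr(x\gamma y)=\tr(\gamma yx)$, the norm of $B$ is the operator norm of $\sum_{z\in\SL_2(\ell)}e(\tr(\gamma z)/\ell)\,z$ in the regular representation. Each irreducible representation of $\SL_2(\ell)$ occurs in an irreducible unitary representation $\rho$ of $\GL_2(\ell)$, where this element acts as
\[
\rho(\gamma)^{-1}\sum_{\det x=\det\gamma}e(\tr x/\ell)\rho(x).
\]
By Section~\ref{S:prior}\eqref{B:kondo} its norm is at most $2\ell^{3/2}$.

Now suppose $j\ge2$, so that $\ell\mid n$. Choose $W\in M_2(\Z/n\Z)$ with $\xi(I+(m/n)Z)=e(-\tr(WZ)/n)$. For $u\in U_\xi$, replacing $x$ by $(I+(m/n)Z)x$ multiplies the summand in $B(u,v)$ by
\[
e\bigl(\tr((x\gamma y-W)Z)/n\bigr).
\]
The annihilator of the trace zero matrices under the trace pairing consists of the scalars, also when $\ell=2$. Averaging over $Z$ therefore gives
\begin{equation}\label{E:Bw}
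B(u,v)=\sum_{t\in\Z/n\Z}B_{W+tI}(u,v),
\end{equation}
where $B_w$ is the sum defining $B$ restricted to the pairs with $x\gamma y\equiv w\bmod n$. We have $B_w=0$ unless $\det w\equiv\det\gamma\bmod n$. In that case we claim that $B_w$ has norm at most $c(w)m^{3/2}$, where
\[
c(w)\coloneqq\begin{cases}\sqrt\ell&\text{if }\ell\mid\tr w,\\1&\text{otherwise.}\end{cases}
\]

The congruence $x\gamma y\equiv w$ sets up a bijection between the classes of $x$ and of $y$ modulo $n$. So the matrix of $B_w$ is block diagonal, with square blocks of size $(m/n)^3$ and entries of absolute value $1$. If $j$ is even, then $(m/n)^3=m^{3/2}$ and the claim follows.

If $j$ is odd, then $m=n^2\ell$. Within a block write $x=(I+nX)x_0$ and $y=y_0(I+nY)$, and put $w_0=x_0\gamma y_0$. Then
\[
\tr(x\gamma y)=\tr w_0+n\tr(Xw_0)+n\tr(w_0Y)+n^2\tr(Xw_0Y).
\]
After multiplying rows and columns by complex numbers of absolute value $1$, the entries of the block become $e(\tr(XwY)/\ell)$. The reductions of $X$ and $Y$ modulo $\ell$ run over the trace zero matrices, each occurring $n^3$ times. If the pairing $\tr(XwY)$ on this $3$-dimensional $\F_\ell$-space has rank $R$, then the block has norm $n^3\ell^{3-R/2}$, by orthogonality of characters. A matrix $X$ lies in the left kernel exactly when $Xw$ is scalar, that is, when $X$ is a multiple of $w^{-1}$. Thus $R=3$ if $\ell\nmid\tr w$, and $R=2$ otherwise. This proves the claim.

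The character $\xi^r$ corresponds to $rW$. Replacing $t$ by $rt$ in \eqref{E:Bw}, we obtain
\[
\beta(\xi^r)\le m^{3/2}\sum_{\substack{t\in\Z/n\Z\\ r^2\det(W+tI)\equiv\det\gamma}}c(W+tI).
\]
If $\ell$ is odd, then for each $t$ at most two units $r$ satisfy the congruence, and $c(W+tI)=\sqrt\ell$ for exactly $n/\ell$ values of $t$. The average of the sum over $r$ is then at most $2n(1+\ell^{-1/2})/\varphi(n)<5$. If $\ell=2$, there are at most four units $r$ for each $t$, and the average is at most $4\sqrt2\,n/\varphi(n)<12$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:exp}}

Let $\Xi$ be the group of characters of $A$ that are trivial on $G\cap A$. The projection of $\mathbf 1_G$ to $U_\xi$ is
\[
u_\xi(x)=\frac1{\#A}\sum_{z\in A}\xi(z)^{-1}\mathbf 1_G(zx).
\]
It vanishes unless $\xi\in\Xi$. For $\xi\in\Xi$ it is supported on $AG$, a set of size $\#G\cdot\#\Xi$, where it has absolute value $1/\#\Xi$. So its squared norm is $\#G/\#\Xi$. The same holds for the projection to $V_\xi$. Therefore
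\[
\Bigl|\sum_{x\in G}e\bigl(\tr(\gamma x)/m\bigr)\Bigr|=\frac{|B(\mathbf 1_G,\mathbf 1_G)|}{\#G}\le\frac1{\#\Xi}\sum_{\xi\in\Xi}\beta(\xi).
\]
Each map $\xi\mapsto\xi^r$ with $r\in(\Z/n\Z)^\times$ permutes $\Xi$, so the theorem follows from Proposition~\ref{P:average}.\qed

\section{The distribution of traces in a coset}\label{S:traces}

\subsection{A Fourier norm}

For a continuous function $f$ on $\Zhat$ and $\alpha\in\Q/\Z$, let $\hat f(\alpha)\coloneqq\int f(t)e(-\alpha t)\,dt$, and define
\[
\|f\|\coloneqq\sum_{m\ge1}m\max_{\gcd(r,m)=1}|\hat f(r/m)|.
\]
We view functions on $\Z_M$ as functions on $\Zhat$; for these only $m\mid M^\infty$ contribute. Let $\sigma(t)\coloneqq\sqrt{4q-t^2}/2\pi$, whose integral over $[-2\sqrt q,2\sqrt q]$ is $q$.

\begin{lemma}\label{L:norm}
Suppose $\|f\|<\infty$.
\begin{enumerate}[{\rm(i)}]
\item We have $\sup|f|\le\|f\|$.
\item If $f$ and $f'$ factor through $\Z_M$ and $\Z_{M'}$ with $\gcd(M,M')=1$, then $\|ff'\|=\|f\|\,\|f'\|$.
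\item As $a$ runs over the integers with $a^2<4q$, we have
\[
\sum_af(a)=4\sqrt q\,\hat f(0)+O(\|f\|\log q),\qquad
\sum_a\sigma(a)f(a)=q\hat f(0)+O(\|f\|\sqrt q\log q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_\alpha|\hat f(\alpha)|\le\|f\|$, so the Fourier series converges absolutely and (i) holds. Part (ii) is the Chinese remainder theorem. For (iii) we follow P\'olya and Vinogradov. If $J$ is an interval of length $|J|\le4\sqrt q$, then
\[
\sum_{0<r<m}\Bigl|\sum_{a\in J\cap\Z}e(ra/m)\Bigr|\ll\sum_{0<r\le m/2}\min(\sqrt q,m/r)\ll m\log q.
\]
Hence $\sum_{a\in J\cap\Z}f(a)=|J|\hat f(0)+O(\|f\|\log q)$, which gives the first formula. For the second, take $J=\{t:\sigma(t)>y\}$ and integrate over $0\le y\le\sqrt q/\pi$.
\end{proof}

\subsection{The trace density}

\begin{proposition}\label{P:kappa}
The image under the trace of the probability measure on $C$ has a continuous density $\nu$ on $\Z_M$, and $\kappa\coloneqq\|\nu\|$ satisfies $1\le\kappa\ll i^{2/3+\eps}$. If $X_H=X_0(N)$, then $\kappa\ll N^{1/2+\eps}$.
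\end{proposition}

\begin{proof}
Let $m\mid M^\infty$ and $\gcd(r,m)=1$. Let $G$ be the image of $\Gamma$ in $\SL_2(m)$ and $i_m\le i$ its index. The Fourier coefficient of the measure at $r/m$ is the average of $e(\tr(-r\gamma x)/m)$ over $x\in G$. Since $\#\SL_2(m)\ge m^3/2$, Theorem~\ref{T:exp} bounds its absolute value by
\begin{equation}\label{E:decay}
\min\bigl(1,\ 2\cdot12^{\omega(m)}\,i_m\,m^{-3/2}\bigr).
\end{equation}
Using $\min(1,t)\le t^{2/3+\eps}$, we find that the series defining $\|\nu\|$ is at most
\[
2\,i^{2/3+\eps}\sum_{m\mid M^\infty}12^{\omega(m)}m^{-3\eps/2}.
\]
The last sum is $O(1)^{\omega(M)}\ll M^\eps$, and $M\le2i$. So the Fourier series converges absolutely, the density exists, and $\kappa\ll i^{2/3+\eps}$. The term $m=1$ gives $\kappa\ge1$.

For $X_0(N)$, the number $i_m$ is the index of $\Gamma_0(\gcd(m,N))$, so $i_m\ll N^\eps\gcd(m,N)\le N^{1/2+2\eps}m^{1/2-\eps}$. The second bound in \eqref{E:decay} now gives $\kappa\ll N^{1/2+\eps}$ in the same way.
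\end{proof}

We next express $\nu$ in terms of conjugacy classes. For $\Phi=1$ this is Gekeler's computation \cite{Gekeler}; related refinements appear in \cite{DKS,AG}. For $x\in M_2(\Z_M)$ whose discriminant is nonzero at every $\ell\mid M$, let $b(x)$ be the largest $b\mid M^\infty$ such that $x$ is scalar modulo $b$.

\begin{lemma}\label{L:density}
Let $a\in\Z_M$ be such that $D=a^2-4q$ is nonzero at every $\ell\mid M$. Let $\mathcal B(a)$ be the set of $b\mid M^\infty$ for which $D/b^2$ lies in $\Z_M$ and is congruent to $0$ or $1$ modulo $4\Z_M$. Then $x\mapsto b(x)$ induces a bijection from the $\GL_2(\Z_M)$-conjugacy classes of trace $a$ in $G_q$ to $\mathcal B(a)$. If $A_{a,b}$ represents the class corresponding to $b$, then
\begin{equation}\label{E:density}
\nu(a)=\sum_{b\in\mathcal B(a)}\frac{\Phi(A_{a,b})}{b}\prod_{\ell\mid M}\Bigl(1-\frac{\chi_{D/b^2}(\ell)}{\ell}\Bigr)^{-1}.
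\end{equation}
\end{lemma}

\begin{proof}
A matrix with $b(x)=b$ can be written uniquely as $x=tI+by$, where $t\in\{0,\dots,b-1\}$ and $y$ is nonscalar modulo every $\ell\mid M$. We have
\begin{equation}\label{E:xy}
\tr y=\frac{\tr x-2t}{b},\qquad\det y=\frac{t^2-t\tr x+\det x}{b^2}.
\end{equation}
Take $(\tr x,\det x)=(a,q)$. If both fractions are integral, then $D/b^2=(\tr y)^2-4\det y$. So $b\in\mathcal B(a)$, and $D/b^2$ determines $\tr y$ modulo $2$, hence $t$ modulo $b$. Conversely, if $D/b^2\equiv s\bmod 4$ with $s\in\{0,1\}$, then $t\equiv(a-bs)/2\bmod b$ makes both fractions integral. A matrix that is nonscalar modulo every $\ell\mid M$ has a cyclic vector, so it is conjugate to the companion matrix of its characteristic polynomial. This proves the first assertion.

Let $L\mid M^\infty$ be divisible by a large power of $M$, and let $\Omega_L$ be the set of $x\in M_2(\Z_M)$ with $(\tr x,\det x)\equiv(a,q)\bmod L$. The function $\Phi$ is defined on $\Omega_L$, as it depends only on $x$ modulo $M$. There are $L^3\prod_{\ell\mid M}(1-\ell^{-2})$ matrices of determinant $q$ modulo $L$, so \eqref{E:push} and the continuity of $\nu$ give
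\[
\nu(a)=\prod_{\ell\mid M}(1-\ell^{-2})^{-1}\lim_L\,L^2\int_{\Omega_L}\Phi(x)\,dx,
\]
where $dx$ is now additive Haar measure. For $x\in\Omega_L$ we have $b=b(x)\in\mathcal B(a)$, the value of $t$ is the one found above, and $x$ is conjugate to $A_{a,b}$ modulo $M$. It remains to find the volume of the part of $\Omega_L$ where $b(x)=b$.

The map $y\mapsto tI+by$ multiplies volumes by $b^{-4}$. By \eqref{E:xy}, the pair $(\tr y,\det y)$ ranges over a small set of volume $b^3/L^2$. The map $y\mapsto(\tr y,\det y)$ is smooth on the locus of nonscalar matrices. Over $\F_\ell$ the relevant fiber is a single conjugacy class, of size
\[
\frac{\#\GL_2(\ell)}{\#\F_\ell[y]^\times}=\frac{\ell^2-1}{1-\chi_{D/b^2}(\ell)/\ell}.
\]
By Hensel's lemma the required volume is
\[
b^{-4}\cdot\frac{b^3}{L^2}\prod_{\ell\mid M}\frac{1-\ell^{-2}}{1-\chi_{D/b^2}(\ell)/\ell},
\]
and \eqref{E:density} follows.
\end{proof}

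\begin{remark}\label{R:mass}
The existence of $\nu$ and the proof of Lemma~\ref{L:density} also apply with $M$ replaced by any prime $\ell\ne p$, with $\Gamma_M=\SL_2(\Z_\ell)$ and $\Phi=1$. In that case the right side of \eqref{E:density} is a probability density on $\Z_\ell$, so its integral is $1$.
\end{remark}

\section{Estimating $\#X_H(\F_q)$}\label{S:count}

In this section we prove Theorem~\ref{T:main} and Corollary~\ref{C:X0}. We always write $D=a^2-4q$.

\subsection{Cusps and supersingular points}

\begin{lemma}\label{L:special}
The number of cuspidal or supersingular points in $X_H(\F_q)$ is
\[
s_H(q)+O\bigl((qM)^\eps\kappa\sqrt q\bigr).
\]
\end{lemma}

\begin{proof}
The matrices in \eqref{E:cusps} have trace $a=q+1$, for which $D=(q-1)^2$ is a nonzero square. So the products in \eqref{E:density} are at least $1$. If $b(\smallmat qu01)=b$, then $u\in b\Z_M$, a set of measure $1/b$. Hence $\#X_H^\infty(\F_q)\le\nu(q+1)\le\kappa$.

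We now use Section~\ref{S:prior}\eqref{B:ss}. If $E$ is supersingular with $a^2\ne4q$, then $-D/q\in\{1,2,3,4\}$, so $b(F_E)\le2$. By \eqref{E:density},
\[
\Phi(F_E)\le2\nu(a)\prod_{\ell\mid M}(1+1/\ell)\ll M^\eps\kappa,
\]
and there are $O(\sqrt q\log q)$ such curves. Finally, $\Phi(\pm\sqrt q\,I)$ equals $i$ if $\sqrt q\,I$ lies in $H$ modulo $N$ and equals $0$ otherwise, so the curves with $a^2=4q$ contribute exactly $s_H(q)$ to \eqref{E:moduli}.
\end{proof}

\subsection{Ordinary points}

For positive integers $b,n$ coprime to $pM$ (and hence odd) define the periodic function
\[
\lambda_{b,n}(a)\coloneqq\begin{cases}\kron{D/b^2}{n}&\text{if }b^2\mid D,\\0&\text{otherwise.}\end{cases}
\]
We write $\sum'$ for a sum over positive integers coprime to $pM$. For $a^2<4q$ put
\[
\Lambda(a)\coloneqq\sideset{}{'}\sum_b\ \sideset{}{'}\sum_n\frac{\lambda_{b,n}(a)}{bn}.
\]
Only $b\le2\sqrt q$ contribute. Up to finitely many Euler factors, this is the value at $1$ of the Zagier $L$-series used in \cite{SY}. Let $\eta(a)\coloneqq p/(p-1)$ if $p\nmid a$ and $\eta(a)\coloneqq0$ otherwise, so that $\hat\eta(0)=1$ and $\|\eta\|\le3$.

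\begin{lemma}\label{L:class}
For $a^2<4q$, the contribution to \eqref{E:moduli} of the ordinary curves of trace $a$ is
\[
T(a)=\sigma(a)\eta(a)\nu(a)\Lambda(a).
\]
It is positive whenever $\eta(a)\nu(a)>0$.
\end{lemma}

\begin{proof}
Both sides vanish if $p\mid a$, so suppose $p\nmid a$. The integers $b$ in Section~\ref{S:prior}\eqref{B:ord} are the products $b_1b_2$ with $b_1\in\mathcal B(a)$, $\gcd(b_2,pM)=1$, and $b_2^2\mid D$. The corresponding curves have $F_E$ conjugate to $A_{a,b_1}$. Thus
\[
T(a)=\sigma(a)\sum_{b_1,b_2}\frac{\Phi(A_{a,b_1})}{b_1b_2}\,L\bigl(1,\chi_{D/(b_1b_2)^2}\bigr).
\]
The Euler factors at $\ell\mid M$ do not depend on $b_2$, and those at $\ell\nmid pM$ do not depend on $b_1$. The factor at $p$ is $p/(p-1)$, since $X^2-aX+q$ has distinct roots in $\F_p$. The formula now follows from \eqref{E:density}. If $\nu(a)>0$, then some $\Phi(A_{a,b_1})$ is positive, and so is $T(a)$.
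\end{proof}

\subsection{The main term}

For $1\le y\le q$ let $\Lambda_y(a)$ be the part of $\Lambda(a)$ with $n\le y$.

\begin{lemma}\label{L:main}
We have
\[
\sum_{a^2<4q}\sigma(a)\eta(a)\nu(a)\Lambda_y(a)=q+O\bigl(q^{1+\eps}y^{-1/2}+\kappa\,q^{1/2+\eps}y^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
The function $\lambda_{b,n}$ is the product over $\ell\mid bn$ of the functions $\lambda=\lambda_{\ell^j,\ell^v}$ on $\Z_\ell$, where $\ell^j$ and $\ell^v$ exactly divide $b$ and $n$. Recall that $\ell\nmid 2q$.

If $j=0$ and $v\ge1$, then $\lambda$ has period $\ell$. Its Fourier coefficients at nonzero frequencies are at most $2/\sqrt\ell$ in absolute value: for odd $v$ they are Kloosterman sums divided by $\ell$, and for even $v$ we have $\lambda=1$ outside at most two classes. Thus $\|\lambda\|\le1+2\sqrt\ell$. For $v=1$ we also have $\hat\lambda(0)=-1/\ell$.

If $j\ge1$, then $\lambda$ is supported on at most two classes modulo $\ell^{2j}$, so all its Fourier coefficients are at most $2\ell^{-2j}$. It has period $\ell^{2j}$ if $v=0$ and period $\ell^{2j+1}$ in general. On a class $a=a_0+\ell^{2j}t$ of the support, $D/\ell^{2j}$ modulo $\ell$ is a nonconstant affine function of $t$. So the coefficients with denominator $\ell^{2j+1}$ are at most $2\ell^{-2j-1/2}$, by the evaluation of Gauss sums. Thus $\|\lambda\|\le3$ if $v=0$, and $\|\lambda\|\le3+2\sqrt\ell$ otherwise.

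It follows that $\|\lambda_{b,n}\|\le5^{\omega(bn)}\sqrt n$. The functions $\eta$, $\nu$, and $\lambda_{b,n}$ involve disjoint sets of primes, so Lemma~\ref{L:norm} gives
\[
\sum_{a^2<4q}\sigma(a)\eta(a)\nu(a)\lambda_{b,n}(a)=q\,\hat\lambda_{b,n}(0)+O\bigl(5^{\omega(bn)}\kappa\sqrt{nq}\,\log q\bigr).
\]
We divide by $bn$ and sum over $b\le2\sqrt q$ and $n\le y$. The error terms contribute $O(\kappa q^{1/2+\eps}y^{1/2})$.

By the bounds above, $\sum'_{b,n}|\hat\lambda_{b,n}(0)|\,n^{-1/2-\eps}$ is an Euler product with factors $1+O(\ell^{-1-2\eps}+\ell^{-3/2})$, and so is $O(1)$. If $b>2\sqrt q$ or $n>y$, then $1/bn\le y^{-1/2+\eps}n^{-1/2-\eps}$. Extending the sum of the main terms to all $b,n$ therefore costs $O(q^{1+\eps}y^{-1/2})$. The complete sum is
\[
q\prod_{\ell\nmid pM}\int_{\Z_\ell}\ \sum_{j\ge0,\ \ell^{2j}\mid D}\ell^{-j}\Bigl(1-\frac{\chi_{D/\ell^{2j}}(\ell)}{\ell}\Bigr)^{-1}da,
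\]
which equals $q$ by Remark~\ref{R:mass}.
\end{proof}

\subsection{The tail}

We remove the truncation with H\"older's inequality and a high moment. This device is used for adjoint $L$-values in \cite{KM,Petrow}, and a comparable truncation of $L(1,\chi)$ is used in \cite{DKS}. For a fundamental discriminant $d<0$ and $t>0$ put
\[
\tau_d(t)\coloneqq\sum_{n>t}\frac{\chi_d(n)}n,\qquad S_y(d)\coloneqq\sup_{c\in\Z_{\ge1}}\frac{|\tau_d(y/c)|}{c}.
\]

\begin{lemma}\label{L:moment}
Let $k\ge2$ be an integer and let $y=q^{1/k}$. Then $\sum_{|d|\le4q}S_y(d)^{2k}\ll q^\eps$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{E:tau}
\sum_{|d|\le4q}|\tau_d(t)|^{2k}\ll q^\eps(1+qt^{-k})\qquad\text{for }0<t\le q.
\end{equation}
The case $t<1$ follows from the case $t=1$, since then $\tau_d(t)=1+\tau_d(1)$. Let $t\ge1$. Partial summation gives $\tau_d(q^2)\ll|d|/q^2\ll1/q$, which is negligible. Split the range $t<n\le q^2$ into $O(\log q)$ intervals, each contained in some $(z,2z]$ with $t\le z\le q^2$. The $k$th power of the sum over such an interval has the form $\sum_{n\le(2z)^k}c_n\chi_d(n)$, where $c_n\ll q^\eps z^{-k}$ is independent of $d$. By Section~\ref{S:prior}\eqref{B:HB}, the sum of its square over $d$ is $O(q^\eps(1+qz^{-k}))$. This proves \eqref{E:tau}. Since $y^k=q$ and $k\ge2$, we conclude that
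\[
\sum_{|d|\le 4q}S_y(d)^{2k}\le\sum_{c\ge1}c^{-2k}\sum_{|d|\le 4q}|\tau_d(y/c)|^{2k}\ll q^\eps\sum_{c\ge1}c^{-2k}(1+c^k)\ll q^\eps.\qedhere
\]
\end{proof}

\begin{theorem}\label{T:general}
For every integer $k\ge2$,
\[
\#X_H(\F_q)-q-s_H(q)\ll(qM)^\eps\Bigl(\kappa\,q^{\frac12+\frac1{2k}}+\kappa^{\frac1{2k}}q^{1-\frac1{4k}}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $a^2<4q$ and $p\nmid a$, and write $D=d_af^2$ with $d_a$ a fundamental discriminant. An odd $b$ with $b^2\mid D$ divides $f$, and $\lambda_{b,n}(a)$ equals $\chi_{d_a}(n)$ if $\gcd(n,f/b)=1$ and equals $0$ otherwise. M\"obius inversion gives
\[
\Lambda(a)-\Lambda_y(a)=\sideset{}{'}\sum_{b\mid f}\frac1b\sum_{c\mid pMf/b}\frac{\mu(c)\chi_{d_a}(c)}{c}\,\tau_{d_a}(y/c)\ll(qM)^\eps S_y(d_a).
\]
Combining this with Lemmas~\ref{L:special}, \ref{L:class}, and~\ref{L:main}, we find that for $1\le y\le q$,
\begin{equation}\label{E:master}
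\#X_H(\F_q)-q-s_H(q)\ll(qM)^\eps\Bigl(\kappa\sqrt{qy}+\frac q{\sqrt y}+\sqrt q\sum_{a^2<4q,\ p\nmid a}\nu(a)S_y(d_a)\Bigr).
\end{equation}

Each $d$ equals $d_a$ for at most six values of $a$. Indeed, a root of $X^2-aX+q$ is coprime to its conjugate, so it generates a power of norm $q$ of one of the two primes above $p$ in $\Q(\sqrt d)$. It is thus determined up to conjugation and multiplication by a unit.

Now take $y=q^{1/k}$. By Lemma~\ref{L:norm} we have $0\le\nu\le\kappa$ and $\sum_a\nu(a)\ll\sqrt q+\kappa\log q$. H\"older's inequality and Lemma~\ref{L:moment} give
\[
\sum_a\nu(a)S_y(d_a)\le\Bigl(\sum_a\nu(a)\Bigr)^{1-\frac1{2k}}\Bigl(6\kappa\sum_{|d|\le4q}S_y(d)^{2k}\Bigr)^{\frac1{2k}}\ll q^\eps\bigl(\kappa^{\frac1{2k}}q^{\frac12-\frac1{4k}}+\kappa\bigr).
\]
We insert this in \eqref{E:master}. The term $q/\sqrt y=q^{1-1/2k}$ is absorbed because $\kappa\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} and Corollary~\ref{C:X0}]
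In both cases $M\ll q$ and $\kappa\ll q^{1/2-\delta/2+\eps}$, by Section~\ref{S:prior}\eqref{B:index} and Proposition~\ref{P:kappa}. Take $k=\lceil2/\delta\rceil$, so that $2/\delta\le k\le3/\delta$. The error term in Theorem~\ref{T:general} is then
\[
\ll q^\eps\bigl(q^{1-\delta/4}+q^{1-\delta/4k}\bigr)\ll q^{1-\delta^2/12+\eps},
\]
which is $O(q^{1-\delta^2/13})$ for small enough $\eps$.
\end{proof}

\begin{remark}
A zero-free half-plane would improve the error term. Suppose that the functions $L(s,\chi_d)$ have no zeros in $\operatorname{Re}s>7/8$, as announced in the recent preprint \cite{OpenAI}. Littlewood's argument and Perron's formula then give $S_y(d)\ll q^\eps y^{-1/8}$ for $|d|\le 4q$ and $1\le y\le q$. For $1\le g\le q^{3/4}$ we may take $y=(\sqrt q/g^{2/3})^{8/5}$ in \eqref{E:master}, and the error becomes $O(g^{2/15}q^{9/10+\eps})$. Nothing else in this paper depends on \cite{OpenAI}.
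\end{remark}

\section{Local obstructions}\label{S:local}

\subsection{Curves without points}

The examples rest on the classical fact that a matrix that is scalar modulo $N$ has discriminant divisible by $N^2$. For Frobenius matrices this appears in \cite{Schoof,DT}, and the same congruence is responsible for the constant $4/3$ in the systole bound of Buser and Sarnak \cite{BS}.

\begin{proof}[Proof of Proposition~\ref{P:sharp}]
Modulo $N$, the elements of $H$ are the matrices $tI$ and $t\smallmat100{-1}$, with determinants $t^2$ and $-t^2$. The squares in $(\Z/N\Z)^\times$ are the classes congruent to $1$ modulo $3$. Hence $\det(H)=\Zhat^\times$, and $\Gamma$ is the inverse image of $\{\pm I\}\le\SL_2(N)$. So $i=4N^3/9$, and $X_H$ has the genus of $X(N)$, namely
\[
g=1+\frac{i(N-6)}{12N}=1+\frac{N^2(N-6)}{27}\le\frac{N^3}{27}.
\]

Let $p\equiv1\bmod3$. Modulo $N$, the elements of $H$ of determinant $p$ are scalar. By \eqref{E:moduli} and \eqref{E:cusps}, if $X_H(\F_p)\ne\emptyset$, then either $p\equiv1\bmod N$, or
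\begin{equation}\label{E:cong}
4p\equiv a^2\pmod{N^2}\qquad\text{for some integer }0<a<2\sqrt p.
\end{equation}

Put $x=N^4/10^4$. The interval $(x/2,x]$ contains $(1/4+o(1))x/\log x$ primes $p\equiv1\bmod3$. Only $O(x/N)$ of them are congruent to $1$ modulo $N$. Those satisfying \eqref{E:cong} lie in at most $2\sqrt x=N^2/50$ reduced classes modulo $N^2$. By Section~\ref{S:prior}\eqref{B:BT}, their number is at most
\[
\frac{N^2}{50}\cdot\frac{2x}{(2N^2/3)\log(x/N^2)}=\Bigl(\frac3{25}+o(1)\Bigr)\frac x{\log x}.
\]
Since $3/25<1/4$, for large $N$ a positive proportion of the primes in $(x/2,x]$ have $X_H(\F_p)=\emptyset$. Each of them exceeds $N^4/20000\ge81g^{4/3}/20000>g^{4/3}/250$.
\end{proof}

\subsection{The largest obstruction}

\begin{proof}[Proof of Corollary~\ref{C:local}]
By Lemma~\ref{L:norm} and Proposition~\ref{P:kappa},
\[
\sum_{a^2<4q}\eta(a)\nu(a)=4\sqrt q+O\bigl((g+1)^{2/3+\eps}\log q\bigr),
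\]
with an effective constant. For a suitable $c_\eps$ this is positive whenever $q\ge c_\eps(g+1)^{4/3+\eps}$, and Lemma~\ref{L:class} then provides an ordinary point of $Y_H(\F_q)$.

For $p\nmid N$ the curve $X_H$ is smooth and proper over $\Z_p$, so it has a $\Q_p$-point if and only if it has an $\F_p$-point. This gives the upper bound on $P(g)$. The lower bound follows from Proposition~\ref{P:sharp}, because the ratio of consecutive genera in that family is bounded for $r\ge2$.
\end{proof}

\end{document}
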